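\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[A B\'ezout theorem on compact complex threefolds]
{Degrees of ideal sheaves and a sharp B\'ezout theorem on compact complex threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\omega)$ be a compact Hermitian manifold of dimension $n$. We study the largest number of isolated zeros of an ideal sheaf whose degree with respect to $\omega$ is at most $m$. In the K\"ahler case this number is $O(m^n)$. We first show that its exact order on the standard Hopf manifold is $m^{2n-2}$. We then find the optimal general bound in dimension three: the number is at most $e^{Cm}$ on every threefold, and at least $e^{cm}$ on a suitable Kato threefold. In particular, no polynomial B\'ezout inequality holds on general compact complex manifolds.
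\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected compact complex manifold of dimension $n$ with a Hermitian metric $\omega$. There may be no ample line bundle on $X$, but the degree of an ideal sheaf can still be measured by curvature.

\begin{defn}
Let $\cJ\subset\mathcal{O}_X$ be a nonzero coherent ideal sheaf. A potential of $\cJ$ is a quasi-psh function $\varphi$ which is locally of the form
$$\varphi=\log\sum_j|f_j|^2+O(1),$$
where the $f_j$ generate $\cJ$. We say that $\cJ$ has degree at most $m$ if it has a potential with $dd^c\varphi\geq-m\omega$. We denote by $N_X(m)$ the supremum of the number of isolated points of the zero set $V(\cJ)$, taken over all $\cJ$ of degree at most $m$.
\end{defn}

A change of metric only rescales $m$ by a bounded factor. On $\PP^n$ with the Fubini--Study metric, forms of degree $m$ generate an ideal sheaf of degree at most $m$. So estimating $N_X(m)$ is the B\'ezout problem on $X$. When $X$ is K\"ahler, the answer is $N_X(m)=O(m^n)$, which is the simplest of Demailly's self-intersection inequalities \cite{Dem92}. The same bound holds on all surfaces, thanks to Gauduchon metrics. The proof relies on Stokes' formula. One cannot expect a local substitute, in view of the counterexample of Cornalba and Shiffman to the transcendental B\'ezout problem \cite{CS}.

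For $n\geq3$ the non-K\"ahler case appears as soon as one regularizes a closed positive current $T$. Indeed, the multiplier ideal of $mT$ has degree $O(m)$, and its isolated zeros are atoms of the Monge--Amp\`ere measure of the $m$-th Demailly approximation. The lack of control on such Monge--Amp\`ere masses is a central difficulty in the conjectures of Boucksom \cite{Bou} and Demailly--P\u{a}un \cite{DP} on the existence of K\"ahler currents. Popovici studied their growth in \cite{Pop}. Guedj--Lu \cite{GL} and Boucksom--Guedj--Lu \cite{BGL} proved the two conjectures on manifolds where the masses of bounded $\omega$-psh functions are uniformly bounded. That hypothesis gives $N_X(m)=O(m^n)$ again. Xia and Zhang \cite{XZ} recently showed, by a heat kernel construction of smooth potentials, that it fails on a Hopf threefold.

This leaves the question of what replaces the B\'ezout inequality, and in particular whether some polynomial bound survives. We are not aware of a published upper bound, even for Hopf manifolds. For these we find the exact exponent.

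\begin{prop}\label{hopf}
Let $X=(\C^n\setminus\{0\})/(z\sim2z)$ with $n\geq2$. There are constants $c,C>0$ such that
$$c\,m^{2n-2}\leq N_X(m)\leq C\,m^{2n-2}\qquad\text{for }m\gg1.$$
\end{prop}

Our main result answers the question in dimension three.

\begin{thm}\label{main}
$(i)$ For every compact Hermitian threefold $(X,\omega)$ there is a constant $C$ such that
$$N_X(m)\leq e^{Cm}\qquad\text{for all }m\geq1.$$

$(ii)$ There are a compact Hermitian threefold $(X,\omega)$ and a constant $c>0$ such that
$$N_X(m)\geq e^{cm}\qquad\text{for }m\gg1.$$
The ideals giving this bound are ideals of finite reduced sets.
\end{thm}

Taking products, we see that $N_X$ has polynomial growth for all $X$ of dimension $n$ if and only if $n\leq2$. We also show that the multiplier ideals of one fixed $\omega$-psh function can have almost exponentially many zeros (Proposition \ref{fixed}). We do not determine the optimal upper bound for $n\geq4$. Our examples are $\omega$-psh for a non-closed form $\omega$, so they do not decide the conjectures of \cite{Bou} and \cite{DP}.

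Section 2 collects the basic facts about degrees. Section 3 treats Hopf manifolds. It contains the simplest form of our construction, in which poles are placed along a long piece of a non-compact hypersurface in a cyclic covering. In Section 4 we carry this out on a Kato threefold, where the gluing map multiplies vanishing orders at each turn. Section 5 proves the upper bound, using random hypersurfaces and the Michael--Simon inequality.

\section{Degrees of ideal sheaves}

We put $d^c=\frac{i}{4\pi}(\overline\partial-\partial)$, so that $(dd^c\log|z|^2)^n$ is the unit Dirac mass. The Lelong number $\nu$ of $\log|z|^2$ at $0$ is $1$. A quasi-psh function is $m\omega$-psh if $dd^c\varphi\geq-m\omega$, and the maximum of two such functions is again $m\omega$-psh. We say that $\varphi$ has a \emph{simple pole} at $x$ if $\varphi=\log|z-x|^2+O(1)$ near $x$.

The multiplier ideal $\cI(u)$ consists of the germs $f$ such that $|f|^2e^{-u}$ is integrable. By Skoda's lemma (cf. \cite{Dem12}),
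\begin{equation}\label{skoda}
\{x\mid\nu(u,x)\geq n\}\subset V(\cI(u))\subset\{x\mid\nu(u,x)\geq1\}.
\end{equation}
Recall also that the $\omega$-psh functions with supremum $0$ are bounded in $W^{1,1}(X)$ and have uniformly bounded Lelong numbers.

\medskip
\noindent\textbf{Convention.} Unless otherwise stated, $C$ denotes a constant which depends only on $(X,\omega)$ and on auxiliary choices made once and for all. We fix a smooth nondecreasing function $\chi:(0,+\infty)\to(-\infty,0]$ such that
$$\chi(s)=\log s\ \text{ for }s\leq\tfrac14,\qquad\chi(s)\geq\log s\ \text{ for }s\leq1,\qquad\chi(s)=0\ \text{ for }s\geq1,$$
and we set $\chi(0)=-\infty$.
\medskip

The following standard lemma relates poles to Monge--Amp\`ere masses.

\begin{lemma}\label{mass}
Let $\varphi$ be $m\omega$-psh and locally bounded on a punctured neighborhood of each of the distinct points $x_1,\dots,x_N$. Let $\varphi_k$ be bounded $m\omega$-psh functions decreasing to $\varphi$. Then
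$$\sum_i\nu(\varphi,x_i)^n\leq\liminf_{k\to\infty}\int_X(m\omega+dd^c\varphi_k)^n.$$
If $d\omega=0$, or if $n=2$ and $dd^c\omega=0$, the right hand side equals $m^n\int_X\omega^n$.
\end{lemma}

\begin{proof}
Near $x_i$, choose a smooth $\rho$ with $dd^c\rho\geq m\omega$. By \cite[Chapter III]{Dem}, the currents $(dd^c(\varphi_k+\rho))^p$ converge to $(dd^c(\varphi+\rho))^p$. The limit has no atom for $p<n$, and has an atom of mass at least $\nu(\varphi,x_i)^n$ at $x_i$ for $p=n$. So near $x_i$ the positive measures $(m\omega+dd^c\varphi_k)^n$ converge to a measure with the same atom. The last assertion follows from Stokes' formula.
\end{proof}

Fix finitely many coordinate balls $B_i(5)\subset X$ of radius $5$, relatively compact in their charts, such that the concentric balls $B_i(1)$ cover $X$. We need Demailly's approximation theorem \cite{Dem92} with uniform constants. Its proof is recalled in the appendix.

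\begin{lemma}\label{normal}
Let $u$ be $m\omega$-psh, with $m\geq1$. Then $\cI(u)$ has a potential $\varphi$, smooth outside $V=V(\cI(u))$, with the following properties:

$(i)$ $\max_X\varphi=0$ and $dd^c\varphi\geq-Cm\,\omega$.

$(ii)$ For each $i$ there are holomorphic functions $f_{i,j}$ on $B_i(5)$ such that $\sum_j|f_{i,j}|^2$ converges locally uniformly and
$$\Big|\varphi-\log\sum_j|f_{i,j}|^2\Big|\leq Cm\qquad\text{on }B_i(3)\setminus V.$$
\end{lemma}

Our examples will be built on an infinite cyclic covering $p:\widetilde X\to X$. We write $\omega$ also for $p^*\omega$. If $\phi$ is a quasi-psh function on $\widetilde X$ which vanishes outside a compact set, then
\begin{equation}\label{push}
p_*\phi(x)=\sum_{p(\tilde x)=x}\phi(\tilde x)
\end{equation}
is quasi-psh on $X$. A lower bound for $dd^cp_*\phi$ near $x$ is obtained by adding lower bounds for $dd^c\phi$ near those points of $p^{-1}(x)$ which lie in the support of $\phi$.

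\section{The case of Hopf manifolds}

In this section $X=(\C^n\setminus\{0\})/(z\sim2z)$, and $\pi:X\to\PP^{n-1}$ is the natural elliptic fibration. Put $t=\log|z|^2$. We use the metric
$$\omega=\frac{dd^c|z|^2}{|z|^2}=dd^ct+dt\wedge d^ct,\qquad\text{where }dd^ct=\pi^*\FS.$$
Proposition \ref{hopf} is the combination of the next two statements.

\begin{prop}\label{hopflow}
For every large integer $\ell$, there is a $C\ell\omega$-psh function on $X$ which has $\ell^{2n-2}$ simple poles and is locally bounded elsewhere.
\end{prop}

\begin{proof}
We take the maximum of two nonpositive functions $\lambda$ and $\psi$ on $\C^n\setminus\{0\}$.

\medskip
\textbf{Step 1: A pole along a hyperplane.} Let
$$\lambda=\chi\Big(\frac{|z_n-1|^2}{|z|^2}\Big).$$
It vanishes for $|z|\leq1/2$. Near the sphere $|z|=r\geq1/2$, the isometry $z=r\zeta$ turns it into $\chi(|\zeta_n-r^{-1}|^2/|\zeta|^2)$, and $r^{-1}$ lies in the compact interval $[0,2]$. Moreover $dd^c\lambda\geq-dd^ct$ wherever the argument of $\chi$ is less than $1/4$. Hence $dd^c\lambda\geq-C\omega$ everywhere.

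\medskip
\textbf{Step 2: Poles inside the hyperplane.} Put $t_0=\log(4n)$ and $t_1=2t_0+2$, and assume $\ell\geq2t_1+2$. Define
$$q=\log\Big(\sum_{i<n}|z_i^{\ell^2}-1|^2+|z_n-1|^2\Big),\qquad\kappa(t)=-4\ell\,(\ell-t)_+^2,$$
and let $K=-\kappa(t_0+1)$. We have $q\leq\ell^2(1+t_+)$ everywhere, and $q\geq0$ for $t\geq t_0$. Thus $q-K\geq\kappa(t)$ for $t_0\leq t\leq t_0+1$. Since $\kappa'\geq4\ell^2$ on $(-\infty,t_1+1]$, we also have
$$\kappa(t)+K\geq4\ell^2(t-t_0-1)\geq\ell^2(1+t)\geq q\qquad\text{for }t_1\leq t\leq t_1+1.$$
We can therefore define
$$\psi=\begin{cases}q-K&\text{for }t<t_0+1,\\ \max(q-K,\kappa(t))&\text{for }t_0<t<t_1+1,\\ \kappa(t)&\text{for }t>t_1.\end{cases}$$
As $\kappa'\geq0$ and $\kappa''\geq-8\ell$, this function satisfies
\begin{equation}\label{psihopf}
dd^c\psi\geq-8\ell\,\omega\qquad\text{and}\qquad\psi\leq\kappa(\max(t,t_1))\leq0.
\end{equation}

\textbf{Step 3: Descent to $X$.} The function $\phi=\max(\lambda,\psi)$ vanishes for $|z|\leq1/2$ and for $t\geq\ell$. It has simple poles at the $\ell^{2n-2}$ poles of $q$ and is continuous elsewhere. These poles lie on $\{z_n=1\}$, so they have distinct images in $X$.

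An orbit $\{2^kz\}$ meets the support of $\phi$ in at most $\ell+2$ points. Outside the closed set $A=\{\psi\geq\lambda,\ t\leq\ell\}$, the function $\phi$ is locally equal to $\lambda$ or to $0$. We claim that an orbit meets $A$ at most twice. Indeed, if $z\in A$ and $t\leq\ell-1$, then \eqref{psihopf} gives $\lambda(z)\leq-4\ell$, so
$$|z_n-1|^2\leq e^{t-4\ell}<\tfrac1{16}.$$
An orbit contains at most one such point, and at most one point with $\ell-1\leq t\leq\ell$. It follows that
$$dd^cp_*\phi\geq-\big(C(\ell+2)+16\ell\big)\omega,$$
and $p_*\phi$ is the required function.
\end{proof}

\begin{remark}
After division by $C\ell$ and truncation, Lemma \ref{mass} yields bounded $\omega$-psh functions of mass at least $\ell^{n-2}/C$. This gives a short proof that the masses are unbounded for $n\geq3$, the phenomenon discovered in \cite{XZ}.
\end{remark}

For the upper bound we eliminate the fiber variable. The role of the resultant is played by the fiberwise Monge--Amp\`ere energy, that is, by the metric on the Deligne pairing (cf. \cite{Del}, \cite{BB}). Its Dirichlet part is the energy which appears in the mass identity of \cite{XZ}.

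\begin{prop}\label{hopfup}
We have $N_X(m)\leq Cm^{2n-2}$.
\end{prop}

\begin{proof}
Let $\varphi$ be an $m\omega$-psh potential of $\cJ$, and let $V=V(\cJ)$. The form $d^ct$ descends to $X$, so $\pi^*\FS$ is exact. If $Y\subset X$ is an irreducible analytic set of dimension $d>0$, then $\int_Y\pi^*\FS^d=0$. Hence $\dim\pi(Y)<d$, and $Y$ is a union of fibers. Consequently $\pi(V)$ is a proper analytic subset. Moreover, if $x$ is isolated in $V$, then its fiber meets $V$ in a finite set and $\pi(x)$ is isolated in $\pi(V)$.

\medskip
\textbf{Step 1: The resultant.} Let $E=\C^*/2^{\mathbb{Z}}$, with its flat form $\omega_E$ of area $1$. Cover $\PP^{n-1}$ by finitely many open sets $U$, each relatively compact in a standard affine chart. Then $\pi^{-1}(U)\simeq U\times E$, and the transition maps act on the fibers by translations. There is $M=Cm$ such that on every $U\times E$,
$$m\omega\leq\Omega:=M(\FS+\omega_E).$$

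For a smooth $M\omega_E$-psh function $v$ on $E$, put
$$\cE(v)=\int_Ev\,(2M\omega_E+dd^cv).$$
This functional is translation invariant. It is nondecreasing, because
$$\cE(v)-\cE(v')=\int_E(v-v')(2M\omega_E+dd^cv+dd^cv').$$
If $v$ is not smooth, or is identically $-\infty$, define $\cE(v)$ as the infimum over its smooth $M\omega_E$-psh majorants. By Dini's argument, $\cE(v_k)\to\cE(v)$ whenever smooth $M\omega_E$-psh functions $v_k$ decrease to $v$. We obtain a globally defined function
$$R(b)=\cE(\varphi|_{\pi^{-1}(b)}),\qquad b\in\PP^{n-1},$$
which is locally bounded outside $\pi(V)$.

If $\varphi$ is replaced by a smooth $\Omega$-psh function on $U\times E$, then $R=\pi_*(\varphi(2\Omega+dd^c\varphi))$, and
$$dd^cR=\pi_*\big((\Omega+dd^c\varphi)^2-\Omega^2\big)\geq-2M^2\FS.$$
By convolution, $\varphi$ is locally over $U$ a decreasing limit of such functions. Hence $R$ is $2M^2\FS$-psh.

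\medskip
\textbf{Step 2: Lelong numbers of $R$.} Suppose that $\pi^{-1}(b_0)$ meets $V$ in exactly $k\geq1$ points $x_1,\dots,x_k$. We claim that $\nu(R,b_0)\geq k$. In this step the terms $O(1)$ may depend on $\varphi$.

The restriction of $\varphi$ to this fiber has Lelong number at least $1$ at each $x_i$, so $k\leq M$. Choose $g$ on $E$ with $dd^cg=\sum\delta_{x_i}-k\omega_E$. The function $v_r=\log(e^g+r^2)$ is smooth and $M\omega_E$-psh. Since the generators of $\cJ$ vanish at the $x_i$, we have
$$\varphi|_{\pi^{-1}(b)}\leq v_r+O(1)\qquad\text{for }r=|b-b_0|\to0.$$
By Stokes' formula, the flux of $d^cg$ through $\{g=s\}$ is $k+O(e^s)$ as $s\to-\infty$. Therefore
$$\int_Edv_r\wedge d^cv_r=k\int_{-\infty}^0\Big(\frac{e^s}{e^s+r^2}\Big)^2ds+O(1)=-k\log r^2+O(1).$$
As $\int_Ev_r\,\omega_E$ is bounded, we get $R(b)\leq k\log|b-b_0|^2+O(1)$. This proves the claim.

We now apply Lemma \ref{mass} to $R$ on $\PP^{n-1}$. Since $k\leq k^{n-1}$, the number of isolated points of $V$ is at most $(2M^2)^{n-1}$.
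\end{proof}

\section{An exponential lower bound}

We use Kato's construction of manifolds with a global spherical shell \cite{Kat}. Write the points of $\C^3$ as $z=(x,y)$, with $y=(y_1,y_2)$. Let $G$ be the real $2\times2$ rotation matrix of angle $1$. The linear forms
$$l_j(y)=(G^{-j}y)_1,\qquad j\in\mathbb{Z},$$
have norm one and are pairwise non-proportional.

Blow up the origin of $\C^3$. Then blow up the line along which the exceptional divisor meets the strict transform of the plane $\{l_1=0\}$. Let $\pi:Y\to\C^3$ be the resulting modification, and let $H\subset Y$ be the strict transform of that plane. The first blow-up has the chart $(u,v)\mapsto(u,uv)$, with $v\in\C^2$. The second has the chart $(x,y)\mapsto(u,v)=(xy_1,Gy)$. We obtain an open embedding $\sigma:\C^3\to Y$, whose image is disjoint from $H$, such that
$$F(x,y):=\pi\circ\sigma(x,y)=(xy_1,\ xy_1\,Gy).$$
Note that
\begin{equation}\label{Fid}
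|F|^2=|xy_1|^2(1+|y|^2)\qquad\text{and}\qquad l_j\circ F=xy_1\,l_{j-1}.
\end{equation}

Let $B$ be the open unit ball. By \eqref{Fid}, $F$ maps a neighborhood of $\overline B$ into $B$. Hence
$$W=\pi^{-1}(\overline B)\setminus\sigma(B)$$
is a compact manifold with two boundary spheres, $\partial_+W=\pi^{-1}(\partial B)$ and $\partial_-W=\sigma(\partial B)$. Gluing them by $\sigma\circ\pi$ gives a compact complex threefold $X$. We fix a Hermitian metric $\omega$ on it.

The infinite cyclic covering $\widetilde X$ is the union of copies $W_j$ of $W$, $j\in\mathbb{Z}$, where $\partial_+W_j$ is glued to $\partial_-W_{j+1}$. Near each gluing sphere we use the coordinate $z$. It is given by $\pi$ on $W_j$ and by $\sigma^{-1}$ on $W_{j+1}$.

\begin{prop}\label{curv}
There is a point of $X$, with centered local coordinates $(\xi_1,\xi_2,\xi_3)$, which has the following property. For every integer $\ell\geq3$ there is an integer $a\geq2^{\ell-2}$ such that the ideal $(\xi_1,\xi_2^{a},\xi_3)$, extended by $\mathcal{O}_X$ outside this point, has degree at most $C\ell$.
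\end{prop}

\begin{proof}
\textbf{Step 1: A pole along a hypersurface of $\widetilde X$.} Choose a smooth function $h\geq0$ near $W$ such that
$$h=1-\log|\pi|^2\ \text{ near }\partial_+W,\qquad h\circ\sigma=1-\log(1+|y|^2)\ \text{ near }\partial B.$$
For $j\geq2$, define
$$\lambda=\log\frac{|l_j\circ\pi|^2}{|\pi|^2}-h\qquad\text{on }W_j.$$
Near $\partial_+W_j$ this equals $\log|l_j|^2-1$. By \eqref{Fid}, near $\partial_-W_j$ it equals $\log|l_{j-1}|^2-1$. So the definitions agree on consecutive pieces.

On $W_1$ we take $\lambda=\log\|s_H\|^2$, where $s_H$ is the canonical section of $\mathcal{O}(H)$. Since $H$ does not meet $\partial_-W$, a partition of unity gives a smooth metric for which $\lambda\leq0$, $\lambda=\log|l_1|^2-1$ near $\partial_+W_1$, and $\lambda=0$ near $\partial_-W_1$. Finally we put $\lambda=0$ on $W_j$ for $j\leq0$.

The map $[\pi]:Y\to\PP^2$ is holomorphic, and $dd^c\lambda\geq-[\pi]^*\FS-dd^ch$ near $W_j$ for $j\geq2$. This lower bound does not depend on $j$. Hence
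$$\lambda\leq0\qquad\text{and}\qquad dd^c\lambda\geq-C\omega\qquad\text{on }\widetilde X.$$

\textbf{Step 2: A function with large vanishing order.} The maps $F^{\ell-j}\circ\pi$ on $W_j$ glue to a holomorphic map $\Phi:\bigcup_{j\leq\ell}W_j\to\overline B$. The function $\psi=\chi(4|\Phi|^2)$ vanishes near $\partial_+W_\ell$, and we extend it by $0$ to $\widetilde X$. By the Cauchy inequalities, the iterates of $F$ have uniformly bounded derivatives near $\overline B$. So $dd^c\psi\geq-C\omega$, with $C$ independent of $\ell$.

The function $\phi_0=\max(\lambda,\psi)$ is thus $C\omega$-psh. It vanishes outside $W_1\cup\dots\cup W_\ell$, and $e^{\phi_0}$ is continuous. Let $Z=\{\phi_0=-\infty\}$.

Choose a point $o\in\partial_+W_1$ at which $x=l_1=0$. Take affine coordinates centered at $o$, with $\xi_1=l_1$ and $\xi_2=x$. Fix a small closed polydisc $P=\{\max_i|\xi_i|\leq r\}$, independent of $\ell$, on which $y\neq0$ and
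$$\lambda=\log|\xi_1|^2-1,\qquad\Phi=F^{\ell-1}.$$

We have $F^k(x,y)=(x_k,c_kG^ky)$, where $x_0=x$, $c_0=1$ and
$$x_{k+1}=x_k\,c_k\,l_{-k},\qquad c_{k+1}=x_{k+1}\,c_k.$$
So $x_k$ and $c_k$ are monomials in $x,l_0,l_{-1},\dots,l_{1-k}$. Their exponents $a_k$ and $b_k$ in $x$ satisfy
$$a_1=b_1=1,\qquad a_{k+1}=a_k+b_k,\qquad b_{k+1}=a_{k+1}+b_k.$$
Hence $b_k\geq a_k\geq2^{k-1}$ for $k\geq1$. None of the forms $l_0,l_{-1},\dots$ vanishes on $P\cap\{l_1=0\}$. With $a=a_{\ell-1}$, we conclude that
\begin{equation}\label{ZP}
Z\cap P=\{\xi_1=\xi_2=0\},\qquad\phi_0=\log(|\xi_1|^2+|\xi_2|^{2a})+O(1)\ \text{ near }o.
\end{equation}
Here the neighborhood of $o$ and the bounded term may depend on $\ell$.

\medskip
\textbf{Step 3: Isolating the pole.} Let $\mu=\chi(4|\xi_3|^2/r^2)$ in the interior of $P$, and $\mu=0$ elsewhere. This function is $C\omega$-psh outside the compact set
$$\Sigma=\{\max(|\xi_1|,|\xi_2|)=r,\ |\xi_3|\leq r/2\}.$$
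By \eqref{ZP}, $\Sigma$ does not meet $Z$. We can therefore choose $K>0$ such that $\phi_0>-K$ on $\Sigma$. Put
$$\phi=\max(\phi_0,\mu-K).$$
It coincides with $\phi_0$ near $\Sigma$, so it is $C\omega$-psh on $\widetilde X$. It vanishes outside $W_1\cup\dots\cup W_\ell$, it is locally bounded outside $o$, and
$$\phi=\log(|\xi_1|^2+|\xi_2|^{2a}+|\xi_3|^2)+O(1)\qquad\text{near }o.$$
Each fiber of $p$ meets its support in at most $\ell+1$ points. Thus $p_*\phi$ is a $C\ell\omega$-psh potential of the given ideal.
\end{proof}

We now split this multiple point into simple ones, which proves Theorem \ref{main} $(ii)$.

\begin{prop}\label{split}
For every integer $\ell\geq3$, there is a $C\ell\omega$-psh function on $X$ which has at least $2^{\ell-2}$ simple poles and is locally bounded elsewhere.
\end{prop}

\begin{proof}
Let $\varphi$ be the potential just constructed, and let $f=(\xi_1,\xi_2^a,\xi_3)$. On a small ball $U$ around the pole, replace $2\varphi$ by $\max(2\varphi,\log|f|^2-K)$. For $K$ large this changes nothing near $\partial U$. The new function equals $\log|f|^2-K$ on a smaller ball $U'$.

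Let $\theta$ be a cut-off function with compact support in $U'$, equal to $1$ on a concentric ball $U''$. On $U'$ we replace $f$ by
$$f_\epsilon=(\xi_1,\ \xi_2^a-\epsilon\theta,\ \xi_3).$$
For small $\epsilon\neq0$, the map $f_\epsilon$ is holomorphic on $U''$ and has $a$ simple zeros there. On $\overline{U'}\setminus U''$, the function $\log|f_\epsilon|^2$ tends to $\log|f|^2$ in $C^2$ as $\epsilon\to0$. So it is $\omega$-psh there for small $\epsilon$, and the resulting function has the required properties.
\end{proof}

\begin{remark}
Let $n>3$, and let $v$ be a quasi-psh function on $\PP^{n-3}$ with one simple pole, locally bounded elsewhere. Taking the maximum of $v$ and the functions above, we get $N_{X\times\PP^{n-3}}(m)\geq e^{cm}$ for large $m$.
\end{remark}

Almost the same growth occurs for the multiplier ideals of a single function.

\begin{prop}\label{fixed}
Let $\delta_k>0$ be any sequence tending to $0$. There is an $\omega$-psh function $u$ on $X$ such that $V(\cI(ku))$ is finite for every $k$, and
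$$h^1(X,\cI(ku))\geq\#V(\cI(ku))-1\geq e^{\delta_kk}$$
for infinitely many $k$.
\end{prop}

\begin{proof}
Let $\varphi_\ell$ be the function of Proposition \ref{split}, normalized by $\sup\varphi_\ell=0$. It is $A\ell\omega$-psh for some fixed integer $A$. Choose $\ell_j\geq20$ so large that $k_j=3\cdot2^jA\ell_j$ satisfies $\delta_{k_j}k_j\leq\ell_j/2$. The series
$$u=\sum_{j\geq1}\frac{\varphi_{\ell_j}}{2^jA\ell_j}$$
defines an $\omega$-psh function. The Lelong numbers of its tails tend uniformly to $0$, so $\nu(u,x)=0$ outside a countable set. By \eqref{skoda}, the analytic set $V(\cI(ku))$ is countable, hence finite.

Since $k_ju\leq3\varphi_{\ell_j}$, the set $V(\cI(k_ju))$ has at least $2^{\ell_j-2}\geq e^{\ell_j/2}+1$ points. The inequality for $h^1$ follows from the exact sequence
$$\C=H^0(X,\mathcal{O}_X)\to H^0(X,\mathcal{O}_X/\cI(ku))\to H^1(X,\cI(ku)).$$
\end{proof}

\section{A B\'ezout theorem in dimension three}

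In this section $X$ is an arbitrary compact threefold, and we prove Theorem \ref{main} $(i)$. By \cite{Gau} we may assume that $dd^c\omega^2=0$. We put $\eta=dd^c\omega$.

The idea is to truncate a potential at depth $t$ and to follow its mass as $t$ increases. Locally, the curvature of the potential is close to the current of integration on a hypersurface. The Sobolev inequality on this hypersurface shows that each doubling of the mass uses a definite amount of its volume. The total volume is $O(m)$, so the mass can double only $O(m)$ times.

Let $u$ be a potential of $\cJ$. By \eqref{skoda}, the ideals $\cJ$ and $\cI(3u)$ have the same zero set $V$. We apply Lemma \ref{normal} to $3u$ and multiply $m$ by a constant. It then suffices to bound the number of isolated poles of a function $\varphi$ as in that lemma, with
$$T:=m\omega+dd^c\varphi\geq0.$$
On $X\setminus V$ we write $\tau=-\varphi\geq0$ and $\Xi=d\varphi\wedge d^c\varphi$. Define
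$$I(t)=\int_{\{\tau<t\}}\Xi\wedge\eta,\qquad\beta(t)=\max\Big(m^2,\ \sup_{s\leq t}|I(s)|\Big).$$

A \emph{truncation of depth $t$} is a smooth convex function $g$ on $\mathbb{R}$ such that $0\leq g'\leq1$ and $g'=0$ on $(-\infty,-t]$. Then $g(\varphi)$ is smooth on $X$, and
\begin{equation}\label{Tg}
T_g:=m\omega+dd^cg(\varphi)=(1-g')m\omega+g'T+g''\,\Xi\geq g''(\varphi)\,\Xi.
\end{equation}

\begin{lemma}\label{basic}
$(i)$ The function $I$ is $Cm$-Lipschitz.

$(ii)$ Let $\rho$ be a smooth function on $\mathbb{R}$, constant near $-\infty$, with $\rho(0)=0$. Then
$$\|\rho(\varphi)\|_{L^1}+\|d\rho(\varphi)\|_{L^1}+\|dd^c\rho(\varphi)\|_{L^1}\leq Cm\Big(\sup|\rho'|+\int_{\mathbb{R}}|\rho''|\Big).$$

$(iii)$ If $g$ is a truncation of depth $t$, then
$$\int_XT_g\wedge T\wedge\omega\leq C\beta(t)\qquad\text{and}\qquad\int_XT_g^3\leq Cm\,\beta(t).$$
\end{lemma}

\begin{proof}
The Gauduchon condition gives $\int_XT_g\wedge\omega^2=\int_XT\wedge\omega^2=m\int_X\omega^3$. In \eqref{Tg}, the function $g''$ can be any smooth compactly supported probability density. So the image of the measure $\Xi\wedge\omega^2$ under $\varphi$ has density at most $Cm$. This implies $(i)$. Together with $\|\varphi\|_{W^{1,1}}\leq Cm$, it also implies $(ii)$.

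Integration by parts gives
\begin{align*}
\int_XT_g\wedge T\wedge\omega&=m^2\int_X\omega^3-\int_Xg'(\varphi)\,\Xi\wedge\eta,\\
\int_XT_g^3&=m^3\int_X\omega^3-3m\int_Xg'(\varphi)^2\,\Xi\wedge\eta.
\end{align*}
Both $g'(\varphi)$ and $g'(\varphi)^2$ are integrals of the indicator functions of the sets $\{\tau<s\}$, $s\leq t$, against positive measures of mass at most $1$. This proves $(iii)$.
\end{proof}

The main point is that $I$ varies little across a slab on which $T$ has small mass, however long the slab is.

\begin{lemma}\label{gap}
There are constants $\delta\in(0,1)$ and $C_0$, depending only on $(X,\omega)$, with the following property. Put $L_0=m^2/\delta$. Assume that $a\geq L_0$, $b\geq a+2$ and
\begin{equation}\label{small}
\int_{\{a-L_0<\tau<b+L_0\}}T\wedge\omega^2\leq\delta.
\end{equation}
Then
$$|I(b)-I(a)|\leq\tfrac14\beta(b)+C_0m^2.$$
\end{lemma}

Let us first see how this lemma implies the theorem.

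\begin{proof}[Proof of Theorem \ref{main} $(i)$]
Let $\Lambda$ be a large constant. Suppose that $|I|$ reaches the value $2^J\Lambda m^3$ for some integer $J\geq1$. For $0\leq j\leq J$, let $t_j$ be the first $t\geq0$ at which $|I(t)|=2^j\Lambda m^3$. Then $\beta(t_j)=2^j\Lambda m^3$, and
$$|I(t_{j+1})-I(t_j)|\geq\tfrac12\beta(t_{j+1})>\tfrac14\beta(t_{j+1})+C_0m^2.$$
By Lemma \ref{basic} $(i)$, the numbers $t_0$ and $t_{j+1}-t_j$ are at least $\Lambda m^2/C\geq2L_0$. So Lemma \ref{gap} shows that each of the $J$ sets $\{t_j-L_0<\tau<t_{j+1}+L_0\}$ has mass greater than $\delta$ for $T\wedge\omega^2$. A point belongs to at most two of these sets. Hence $J\delta\leq2m\int_X\omega^3$.

We conclude that $\beta(t)\leq e^{Cm}$ for all $t$. Now take truncations $g_k$ decreasing to the identity. Since $\nu(\varphi,x)\geq1$ on $V$, Lemma \ref{mass} and Lemma \ref{basic} $(iii)$ show that $V$ has at most $Cm\,e^{Cm}$ isolated points.
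\end{proof}

It remains to prove Lemma \ref{gap}. We use Gaussian holomorphic functions, as in \cite{SZ}, and the Michael--Simon inequality in the following form. Let $D$ be an effective divisor in an open subset of $\C^3$. Counted with multiplicities, it is a stationary integral varifold of real dimension $4$. So $\|h\|_{L^{4/3}(D)}\leq C\|\nabla^Dh\|_{L^1(D)}$ for every compactly supported Lipschitz function $h\geq0$, where $C$ is universal and $\nabla^D$ is the tangential gradient (\cite{MS}, \cite[\S18]{Sim}). Applying this to $h^3$, we get
\begin{equation}\label{sob}
\Big(\int_Dh^4\Big)^{1/2}\leq C\int_D|\nabla^Dh|^2.
\end{equation}

\begin{proof}[Proof of Lemma \ref{gap}]
Write $\beta=\beta(b)$. By Lemma \ref{basic} $(i)$, we have $\beta(b+1)\leq C\beta$. Let $\epsilon\in(0,1)$ be a small constant to be chosen, and put $L=\beta/\epsilon$. The constants $C$ below do not depend on $\epsilon$ or $\delta$. Set
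$$s=\min(\tau-a,\,b-\tau),\qquad S_k=\{s>(2^k-1)L\}\quad(k\geq0).$$
Thus $S_0=\{a<\tau<b\}$, and $S_k$ is empty for large $k$.

\medskip
\textbf{Step 1: Localization.} Choose a smooth function $\rho$ with $\rho(0)=0$, $0\leq\rho'\leq1$ and $\int|\rho''|\leq2$, such that $\rho'$ is supported in $[-b,-a]$ and equals $1$ on $[-b+1,-a-1]$. By the density bound in the proof of Lemma \ref{basic} and Stokes' formula,
\begin{align*}
I(b)-I(a)&=\int_X\rho'(\varphi)\,\Xi\wedge\eta+O(m)\\
&=\int_Xd\rho(\varphi)\wedge d^c\omega\wedge dd^c\varphi+O(m).
\end{align*}
Let $(\theta_i)$ be a partition of unity subordinate to the balls $B_i(1)$, and put
$$\gamma_i=\theta_i\,d\rho(\varphi)\wedge d^c\omega.$$
It is enough to prove that for small $\epsilon$, and for $\delta$ small in terms of $\epsilon$,
\begin{equation}\label{goal}
\Big|\int_Xdd^c\varphi\wedge\gamma_i\Big|\leq C\sqrt\epsilon\,\beta+Cm^2.
\end{equation}
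We fix $i$ and drop it from the notation. As $d\gamma=-d\rho(\varphi)\wedge d(\theta\,d^c\omega)$, the form $dd^c\gamma$ involves only $d\rho(\varphi)$ and $dd^c\rho(\varphi)$. So $\|dd^c\gamma\|_{L^1}\leq Cm$ by Lemma \ref{basic} $(ii)$.

\medskip
\textbf{Step 2: Choice of a hypersurface.} Let $f=\sum_jc_jf_j$, where the $f_j$ come from Lemma \ref{normal} $(ii)$ and the $c_j$ are independent standard complex Gaussian variables. Almost surely $f$ is a nonzero holomorphic function on $B(5)$. Let $D$ be its divisor. At each point outside $V$, the variable $f/(\sum|f_j|^2)^{1/2}$ is a standard Gaussian. Therefore
$$\mathbb{E}\,\big|\log|f|^2-\varphi\big|\leq Cm\qquad\text{on }B(3)\setminus V.$$
By the Lelong--Poincar\'e formula and Fubini's theorem, every smooth $4$-form $\alpha$ with compact support in $B(3)$ satisfies
\begin{equation}\label{compare}
\mathbb{E}\,\Big|\int_D\alpha-\int_Xdd^c\varphi\wedge\alpha\Big|\leq Cm\,\|dd^c\alpha\|_{L^1}.
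\end{equation}
Fix a cut-off function $0\leq\zeta\leq1$ with compact support in $B(3)$, equal to $1$ on $B(2)$. We use \eqref{compare} in three ways.

First, for $\alpha=\gamma$ the right hand side is at most $Cm^2$.

Second, choose $0\leq\rho_0\leq1$, equal to $1$ on $[-b,-a]$ and supported in $(-b-L_0,-a+L_0)$, with $\sup|\rho_0'|+\int|\rho_0''|\leq C/L_0$. Take $\alpha=\zeta\rho_0(\varphi)\omega^2$. Then \eqref{small} and Lemma \ref{basic} $(ii)$ give
$$\mathbb{E}\,\vol(D\cap B(2)\cap S_0)\leq C(\delta+m^2/L_0)\leq C\delta.$$

Third, let $g$ be a truncation of depth $b+1$, and take $\alpha=\zeta\,T_g\wedge\omega$. The form
$$dd^c\alpha=m\,dd^c(\zeta\omega^2)+dd^cg(\varphi)\wedge dd^c(\zeta\omega)$$
has $L^1$ norm at most $Cm$. So Lemma \ref{basic} $(iii)$ gives $\mathbb{E}\int_D\alpha\leq C\beta$. On $S_0\setminus S_{k+1}$, the values of $\varphi$ lie in two subintervals of $[-b,-a]$, each of length at most $2^{k+1}L$. We can choose $g$ with $g''\geq(C2^kL)^{-1}$ on these intervals. By \eqref{Tg}, the energy
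$$E_k=\int_{D\cap B(2)\cap(S_0\setminus S_{k+1})}|\nabla^D\varphi|^2$$
therefore has expectation at most $C2^kL\beta$.

Since $\sum(k+1)^{-2}<+\infty$, Markov's inequality provides one divisor $D$ for which all the following bounds hold:
\begin{gather}
\Big|\int_D\gamma-\int_Xdd^c\varphi\wedge\gamma\Big|\leq Cm^2,\label{D1}\\
\vol(D\cap B(2)\cap S_0)\leq C\delta,\label{D2}\\
E_k\leq C(k+1)^22^kL\beta\qquad\text{for every }k\geq0.\label{D3}
\end{gather}

\textbf{Step 3: A De Giorgi iteration.} Put $r_k=1+\frac1{k+1}$ and
$$A_k=\vol(D\cap B(r_k)\cap S_k).$$
Let $0\leq\zeta_k\leq1$ be supported in $B(r_k)$ and equal to $1$ on $B(r_{k+1})$, with $|\nabla\zeta_k|\leq C(k+1)^2$. The function
$$h=\zeta_k\cdot\min\Big(1,\ \frac{(s-(2^k-1)L)_+}{2^kL}\Big)$$
vanishes near $V$, so it is Lipschitz. It equals $1$ on $B(r_{k+1})\cap S_{k+1}$. By \eqref{sob} and \eqref{D3},
$$A_{k+1}^{1/2}\leq C\Big((k+1)^4A_k+\frac{E_k}{4^kL^2}\Big)\leq C_1\big((k+1)^4A_k+(k+1)^22^{-k}\epsilon\big).$$
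Choose $C_2\geq1$, and then $\epsilon$ small, so that for all $k\geq0$,
$$C_1(k+1)^22^{-k}\leq\tfrac12C_2(\tfrac23)^{k+1}\qquad\text{and}\qquad C_1C_2\,\epsilon\,(k+1)^4(\tfrac23)^k\leq\tfrac13.$$
By \eqref{D2}, we have $A_0\leq\epsilon^2$ if $\delta$ is small enough in terms of $\epsilon$. Induction on $k$ now gives
$$A_k^{1/2}\leq C_2\,\epsilon\,(\tfrac23)^k\qquad\text{for every }k\geq0.$$

Finally, apply the Cauchy--Schwarz inequality on each set $S_k\setminus S_{k+1}$:
\begin{align*}
\Big|\int_D\gamma\Big|&\leq C\int_{D\cap B(1)\cap S_0}|\nabla^D\varphi|\leq C\sum_kA_k^{1/2}E_k^{1/2}\\
&\leq C\epsilon\sqrt{L\beta}\,\sum_k(k+1)\Big(\frac{2\sqrt2}{3}\Big)^k\leq C\sqrt\epsilon\,\beta.
\end{align*}
Together with \eqref{D1}, this is \eqref{goal}.
\end{proof}

\begin{remark}
By Lemma \ref{normal} and Theorem \ref{main} $(i)$, for any $\omega$-psh function $u$ on a threefold the set $V(\cI(ku))$ has at most $e^{Ck}$ isolated points. Proposition \ref{fixed} shows that no prescribed subexponential function of $k$ can replace this bound, even up to a factor depending on $u$.
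\end{remark}

\section{Appendix}

We prove Lemma \ref{normal}. The argument is Demailly's gluing of local Bergman kernels \cite{Dem92}. We only keep track of the dependence on $m$.

\begin{proof}[Proof of Lemma \ref{normal}]
Let $z_i$ denote the coordinate on $B_i(5)$. Let $(f_{i,j})_j$ be an orthonormal basis of the space of holomorphic functions on this ball with $\int|f|^2e^{-u}\omega^n<+\infty$, and put $K_i=\sum_j|f_{i,j}|^2$. The function $u+Cm|z_i|^2$ is psh and defines the same space. So the $f_{i,j}$ generate $\cI(u)$, and $\log K_i$ is a psh potential of $\cI(u)$ on $B_i(5)$, smooth outside $V$ (cf. \cite{Dem92}, \cite{Dem12}).

We claim that
\begin{equation}\label{kernels}
K_i\leq e^{C_3m}K_k\qquad\text{on }\overline{B_i(4)}\cap\overline{B_k(4)},
\end{equation}
where $C_3$ does not depend on $u$ or $m$. Let $x$ be a point of this intersection, and let $f$ be a function of norm one on $B_i(5)$ with $|f(x)|^2=K_i(x)$. Let $\theta$ be a cut-off function supported in $B_i(5)\cap B_k(5)$, with $|\overline\partial\theta|\leq C$, and equal to $1$ on a ball of fixed radius around $x$. By H\"ormander's theorem we can solve $\overline\partial v=f\,\overline\partial\theta$ on $B_k(5)$, with the weight
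$$u+(Cm+1)|z_k|^2+n\log|z_k-z_k(x)|^2.$$
The last term forces $v(x)=0$, and the estimate gives $\int|v|^2e^{-u}\omega^n\leq e^{Cm}$. Thus $\theta f-v$ is holomorphic on $B_k(5)$, takes the value $f(x)$ at $x$, and has norm at most $e^{Cm}$. This proves \eqref{kernels}.

For $x\notin V$, let $\varphi(x)$ be a regularized maximum of the numbers
$$\log K_i(x)-(C_3+1)\,m\,|z_i(x)|^2,\qquad x\in B_i(4).$$
We use a regularized maximum which differs from the maximum by at most $1$, and which ignores every entry lying at least $2$ below another one \cite[I.5.18]{Dem}. By \eqref{kernels}, near $\partial B_i(4)$ the $i$-th entry lies at least $2$ below any entry $k$ with $x\in B_k(1)$. Hence $\varphi$ is smooth and $Cm\omega$-psh on $X\setminus V$. It satisfies $|\varphi-\log K_i|\leq Cm$ on $B_i(3)\setminus V$, so it extends across $V$ as a potential of $\cI(u)$. It remains to subtract $\max_X\varphi$ and to rescale the $f_{i,j}$ accordingly.
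\end{proof}

\end{document}
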